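\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Em}{\mathbf E_m}
\newcommand{\Et}{\mathsf E_t}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\J}{\mathcal J}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathfrak e_N}
\newcommand{\la}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Mean-field limit for three-dimensional Coulomb point charges in a generic magnetic field: pairwise taming and propagation of chaos without cut-off or thermal noise}
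\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ point charges in $\R^3$ which move deterministically under their exact Coulomb repulsion and a spatially uniform external magnetic field $B(t)$. The initial data are i.i.d.\ with a smooth density that need not be close to equilibrium.

We obtain three results on a short time interval independent of $N$.
(a) For almost every realisation of an arbitrarily weak continuous random perturbation of a given field, the particles converge to the magnetised Vlasov--Poisson system.
(b) With probability tending to one, observables converge at rate $(\log N/N)^{1/2}$ and trajectories at an algebraic rate.
(c) There are deterministic fields, vanishing like a power of $N$, along which the limit is the classical Vlasov--Poisson system.
The proof tames the pair kernel at several scales, in the analysis only, and estimates the resulting errors by conditioning on single particles. The case $B\equiv0$ remains open.
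\end{abstract}

\textbf{MSC2020 subject classifications:} Primary: 35Q83, 82C22. Secondary: 60K35, 60H50.

\tableofcontents

\section{Introduction}

The Vlasov--Poisson system is the basic kinetic model of a collisionless plasma. It is a McKean--Vlasov equation whose Vlasov kernel is the Coulomb force, and it is expected to describe a large system of point charges obeying Newton's law. For Lipschitz forces this mean-field limit, or \emph{propagation of chaos} (PoC), is classical \cite{BH,Dob}. For the Coulomb force in dimension three it is a long-standing open problem. The difficulty is that two charges passing within distance $1/N$ are deflected by an angle of order one, and deterministic dynamics offers no evident reason why such encounters should remain rare.

With $K(y)=y/|y|^3$ and $n=N-1$, we study the interacting particle system (IPS)
\begin{equation}\label{IPS}
\dot x_i=v_i,\qquad \dot v_i=\frac1n\sum_{j\ne i}K(x_i-x_j)+v_i\times B(t),\qquad i=1,\dots,N,
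\end{equation}
where $B$ is a prescribed continuous function of time. Its formal limit is the magnetised Vlasov--Poisson system (see \cite{Rege})
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv .
\end{equation}
Our aim is to derive \eqref{VP} from \eqref{IPS} for generic $B$.
\smallskip

\emph{Mean-field limits with singular forces.}
Hauray and Jabin \cite{HJ} treated forces of size $|y|^{-s}$ with $s<1$, and Bresch, Duerinckx and Jabin \cite{BDJ} treated locally square-integrable forces. The closest works to ours are those of Duerinckx and Jabin \cite{DJ}, who reach the Coulomb force in dimension two, and of Nam and Nguyen \cite{NN}, who cover the whole sub-Coulomb range in dimension three, without a rate. Both leave the three-dimensional Coulomb case open. As explained in \cite{DJ}, velocity averaging gains at most half a derivative, and $K$ just fails to belong to $H^{-1/2}_{\rm loc}$.

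For $K$ itself the limit is known in three settings: for monokinetic data \cite{Ser}; with a cut-off at distance $N^{-1/3+}$ \cite{LP} or $N^{-5/12+}$ \cite{FP}; and when each particle is driven by its own Brownian motion, which adds a Fokker--Planck term to the limit. In the last setting, building on \cite{BJS}, Feng and Wang \cite{FW} treated short times and Jiang and Wu \cite{JWu} all finite times. Table \ref{tab} summarises the situation.

\begin{table}[htb]
\centering\footnotesize
\caption{Mean-field limits for second-order systems in dimension three}\label{tab}
\begin{tabular}{|c|c|c|c|c|}\hline
Paper&Force&Cut-off&Individual noise&Main restriction\\\hline\hline
\cite{HJ}&$|y|^{-s}$, $s<1$&no&no&\\\hline
\cite{BDJ}&$L^2_{\rm loc}$&no&not needed&\\\hline
\cite{NN}&sub-Coulomb&no&no&no rate\\\hline
\cite{Ser}&Coulomb&no&no&monokinetic data\\\hline
\cite{LP,FP}&Coulomb&yes&no&\\\hline
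\cite{FW,JWu}&Coulomb&no&yes&short time in \cite{FW}\\\hline\hline
This work&Coulomb&no&no&generic $B(t)$, short time\\\hline
\end{tabular}
\end{table}

\emph{Our contribution.} We prove quantitative PoC for \eqref{IPS} for almost every field in a class of arbitrarily small continuous perturbations of any given field (Theorem \ref{main} and Corollary \ref{cor}). Once $B$ is fixed, the dynamics is an ordinary differential equation which conserves energy and phase volume. To our knowledge, this is the first derivation of a three-dimensional Vlasov--Poisson system, for smooth data far from equilibrium and on a time interval independent of $N$, from deterministic point charges without cut-off.

We do not settle the case $B\equiv0$, which may lie in the exceptional null set. We treat only repulsive forces. As is usual for \eqref{VP}, the electric field induced by the variation of $B$ is omitted.
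\smallskip

\emph{Pairwise taming and conditioning.}
Related devices appear in the work of Soni, Neelima, Kumar and dos Reis \cite{SNKR} on McKean--Vlasov SDEs with superlinear Vlasov kernels. They tame a kernel by a scalar function of the separation of the pair, so that its antisymmetry survives and double sums can still be symmetrised. They also bound the fluctuations of the interaction by conditioning on one particle, which requires moments of the kernel but no Lipschitz bound. Singular kernels are not considered there.

\emph{Our contribution.} We use a similar taming at small distances. It splits the entropy production of the untamed system, which is the quantity used in the relative entropy method \cite{JW}, into a core, finitely many shells and a far field. Antisymmetry gives each piece a factor that vanishes when the two particles coincide in phase space, and gives each shell mean zero. Each piece is then removed by a two-body corrector, in the manner of perturbed test functions \cite{PSV}, and a second taming together with conditioning controls the three-body error. The outcome is that the $N$-particle density exceeds the tensorised one by at most a small power of $N$. The critical divergence noted in \cite{DJ} thereby becomes a restriction on the time horizon.
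\smallskip

\emph{Generic perturbations.}
Generic irregular perturbations are known to regularise ordinary differential equations \cite{CG}, and a common noise prevents the collapse of finitely many vortices or charges \cite{FGP,DFV}. Our use of the field is inspired by these results. Conditioning one time window earlier is a device familiar from applications of stochastic sewing \cite{Le}.

\emph{Our contribution.} We show that a single field, shared by all particles, decorrelates close encounters in different time windows, with bounds that survive as $N\to\infty$.
\medskip

Section \ref{s2} gives the assumptions and solves \eqref{VP}. Section \ref{s3} states the PoC results and reduces them to an entropy bound. Section \ref{s4} introduces the taming and treats the far field. Close encounters are handled in Section \ref{s5} and the shells in Section \ref{s6}, where the proof is completed. Three auxiliary results are placed in Appendix \ref{app}.

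\subsection*{Notations}
We write $z=(x,v)\in\R^6$, $Z=(z_1,\dots,z_N)$ and $\la z=(1+|z|^2)^{1/2}$. For a pair $(z_1,z_2)$ we always set
\[
y=x_1-x_2,\qquad u=v_1-v_2,\qquad L=y\times u .
\]
The symbols $\PP,\E$ refer to the initial data with the field fixed, and $\mathbf P,\mathbf E$ refer to the field. Integration against $f_t^{\otimes N}$ is denoted by $\mathsf P_t,\Et$. We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $\zeta(x)=1-\chi(|x|)$.

Throughout, $\eta>0$ is a small numerical constant such that $29/(30\eta)$ is an integer. Constants $C$ may depend on $\eta$, $f_0$ and the bound on the field, but not on $N$ or on the realisation of the field. The notation $X\preceq Y$ means $X\le CN^{c\eta}Y$ for a numerical $c$ that does not depend on $\eta$; it absorbs powers of $\log N$. We choose $\eta$ so small that each of the finitely many bounds of the form $X\preceq N^{-c'}$ below, with $c'>0$ numerical, implies $X\le CN^{-2\eta}$. In all proofs $N$ is large.

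\section{Well-posedness of the magnetised Vlasov--Poisson system}\label{s2}

\begin{assumption}\label{A1}
The probability density $f_0$ is positive and satisfies $f_0(z)\le C\la z^{-12}$. The function $\log f_0$ is $C^3$, with bounded derivatives of orders $1$, $2$ and $3$.
\end{assumption}

\begin{assumption}\label{A2}
For a bounded continuous $B^0:[0,\infty)\to\R^3$ and an amplitude $\varepsilon\in(0,1]$,
\[
B(t)=B^0(t)+\varepsilon\sum_{l,m\ge0}2^{-\eta l}\,\omega_{l,m}\,\psi(2^lt-m),\qquad \psi(s)=\sin(2\pi s)\one_{[0,1]}(s),
\]
where the $\omega_{l,m}$ are i.i.d.\ and uniform on the unit ball of $\R^3$.
\end{assumption}

\begin{remark}
Assumption \ref{A1} allows exponential and power-law tails, but not Gaussian ones. It involves no smallness. Every realisation of $B$ is continuous and satisfies $\|B-B^0\|_\infty\le C\varepsilon$.
\end{remark}

The following result is standard. We include it because we need bounds that are uniform in the field. Let $\Xi_{t,s}$ be the characteristic flow of \eqref{VP} from time $t$ to time $s$, and put $\xi=\nabla_v\log f$.

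\begin{theorem}[Existence and uniqueness]\label{WP}
Let Assumption \ref{A1} hold and let $b>0$. There is $T_*\in(0,1]$ such that, for every continuous $B$ with $\|B\|_\infty\le b$, Equation \eqref{VP} has a unique solution on $[0,T_*]$ satisfying
\[
f_t\le C\la z^{-12},\qquad \|E_t\|_{W^{3,\infty}}+\|\nabla\log f_t\|_{W^{2,\infty}}+\|\nabla\Xi_{t,s}\|_\infty\le C .
\]
Moreover, $f_t$ depends only on $B|_{[0,t]}$, the derivative of $\xi$ along characteristics is bounded, and the solutions for two fields satisfy $\|f_t-f_t'\|_{L^1}\le C\|B-B'\|_\infty$.
\end{theorem}

\begin{proof}
Let $E$ be continuous with $\sup_t\|E_t\|_{W^{3,\infty}}\le M$. If $T_*$ is small in terms of $M$ and $b$, the first three derivatives of the associated flow are bounded by a numerical constant, and $\la z/2\le\la{\Xi_{t,s}z}\le2\la z$. Hence $f_t=f_0\circ\Xi_{t,0}$ satisfies $\|\nabla\log f_t\|_{W^{2,\infty}}\le C_0$ and $|\nabla^kf_t|\le C_0\la z^{-12}$ for $k\le3$, with $C_0$ independent of $M$. For a suitable $M$, the map $E\mapsto K*\rho$ therefore preserves this set of fields.

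For two pairs $(E,B)$ and $(E',B')$ at uniform distance $\delta$, Gr\"onwall's lemma gives $|\Xi-\Xi'|\le CT_*\delta\la z$, so that $|f_t-f'_t|\le CT_*\delta\la z^{-11}$. The map is thus a contraction in the uniform norm for small $T_*$. This gives existence, uniqueness and the dependence on $B$. Finally, differentiating the equation for $\log f$ in $v$ shows that the derivative of $\xi$ along characteristics is $-\nabla_x\log f-B\times\xi$.
\end{proof}

\section{The particle system and rates for Propagation of Chaos}\label{s3}

Let $Z_t$ solve IPS \eqref{IPS}, where $Z_0$ has law $f_0^{\otimes N}$ and is independent of the field. Conservation of energy rules out collisions, so the flow is global. It preserves Lebesgue measure. Let $F^{N,k}_t$ be the law of $(z_1(t),\dots,z_k(t))$ \emph{for a fixed field}. For $T\le T_*$ define
\[
S_t=\sum_{i=1}^N\big\{\log f_0(z_i(0))-\log f_t(z_i(t))\big\},\qquad
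\mathcal G_N=\Big\{\sup_{t\le T}S_t<\eta\log N\Big\}.
\]

\begin{theorem}[PoC for exact Coulomb dynamics]\label{main}
Let Assumptions \ref{A1} and \ref{A2} hold. There are $T>0$ and $C$, depending only on $f_0$ and $\|B^0\|_\infty$, with the following property. For all $N\ge3$ and $\varepsilon\in[N^{-\eta},1]$, and for every field outside a set of $\mathbf P$-probability at most $CN^{-2}$:

\noindent\textnormal{(A)} $\PP(\mathcal G_N^c)\le C(\log N)^{-1/2}$.

\noindent\textnormal{(B)} For all $k\le N$,
\[
\sup_{t\le T}\|F^{N,k}_t-f_t^{\otimes k}\|_{L^1}\le C(\log N)^{-1/2}+C(k\log N/N)^{1/2}.
\]
\textnormal{(C)} For all $t\le T$, all measurable $\varphi$ with $|\varphi|\le1$, and all $i\le N$,
\begin{gather*}
\PP\Big(\mathcal G_N\cap\Big\{\Big|\frac1N\sum_j\varphi(z_j(t))-\int\varphi f_t\Big|>2\Big(\frac{\log N}N\Big)^{1/2}\Big\}\Big)\le\frac2N,\\
\E\Big[\one_{\mathcal G_N}\sup_{s\le T}|z_i(s)-\Xi_{0,s}z_i(0)|\Big]\le CN^{-1/3+\eta}.
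\end{gather*}
\end{theorem}

\begin{corollary}\label{cor}
\textnormal{(A)} Fix $B^0$ and $\varepsilon$. For $\mathbf P$-almost every $B$ and every $k$, one has $F_t^{N,k}\to f_t^{\otimes k}$ in $L^1$ as $N\to\infty$, uniformly on $[0,T]$.

\noindent\textnormal{(B)} There are deterministic continuous fields $B_N$ with $\|B_N\|_\infty\le CN^{-\eta}$ along which the same convergence holds, with $f$ the solution of \eqref{VP} for $B\equiv0$.
\end{corollary}

\begin{proof}
Statement (A) follows from Theorem \ref{main} and the Borel--Cantelli lemma. For (B), take $B^0=0$ and $\varepsilon=N^{-\eta}$, pick a non-exceptional field for each large $N$, and use the last bound of Theorem \ref{WP}.
\end{proof}

The proof of Theorem \ref{main} is a bootstrap on the time
\[
\sigma=T\wedge\inf\{t:S_t\ge\eta\log N\}.
\]

\begin{lemma}\label{dom}
For every field, every $t\le T$ and every measurable $H\ge0$, one has $\E[\one_{t\le\sigma}H(Z_t)]\le N^\eta\,\Et H$.
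\end{lemma}

\begin{proof}
By Liouville's theorem, the density of $Z_t$ evaluated at $Z_t$ is $f_0^{\otimes N}(Z_0)=e^{S_t}f_t^{\otimes N}(Z_t)$. On $\{t\le\sigma\}$ we have $e^{S_t}\le N^\eta$.
\end{proof}

We write $\err$ for any nonnegative random variable such that $\E\err\le CN^{-\eta}$ for every field. A family of functions $H_t$ of $Z$, possibly depending on the field, is called \emph{negligible} if $\Et|H_t|\le CN^{-2\eta}$. By Lemma \ref{dom}, both $\int_0^\sigma|H_t(Z_t)|dt$ and its Riemann sums on a deterministic grid are then bounded by $\err$.

A random variable $X$, depending on $N$ and $T$, is called \emph{controlled} if for every $a>0$ and every sufficiently small $T$ there is $C$ such that, outside a set of fields of probability $CN^{-2}$,
\[
\PP(|X|>a\log N)\le C(\log N)^{-1/2},
\]
uniformly in $\varepsilon\in[N^{-\eta},1]$. Finite sums of controlled variables are controlled. Since $S_\sigma=\eta\log N$ on $\mathcal G_N^c$, statement (A) of Theorem \ref{main} follows once we show that $S_\sigma$ is controlled.

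\section{Pairwise taming and the conditioning argument}\label{s4}

\subsection{The tamed kernels}

For $r>0$ define the tamed kernel $K^r(y)=\chi(|y|/r)K(y)$. As in \cite{SNKR}, the taming factor depends only on the separation, so $K^r$ is odd. Since $\rho_t$ is bounded,
\begin{equation}\label{tame}
|K|*\rho_t\le C,\qquad |K^r|^2*\rho_t\le C/r,\qquad |K-K^r|*\rho_t\le Cr .
\end{equation}

For a symmetric function $g(z_1,z_2)$, let $\|g\|_p$ be its norm in $L^p(f_t\otimes f_t)$, and set
\[
\bar g(z_1)=\int g\,f_t(dz_2),\qquad \|g\|_*=\sup_{z_1}\int|g|\,f_t(dz_2),\qquad \hat g=g-\bar g(z_1)-\bar g(z_2)+\int\bar g\,f_t .
\]
If $|g|\le H(y,u)$, then Theorem \ref{WP} gives
\begin{equation}\label{pair}
\|g\|_1\le C\iint H\la u^{-12}dy\,du,\qquad \|g\|_*\le C\sup_u\int H\,dy .
\end{equation}
We use \eqref{pair} repeatedly without further mention. Define
\[
\U_t[g]=\frac1n\sum_{i<j}\hat g(z_i,z_j),\qquad \A[g]=\frac1{n^2}\sum_{i<j}g(z_i,z_j).
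\]
Expanding squares under $f_t^{\otimes N}$ gives
\begin{equation}\label{Ubound}
\Et|\U_t[g]|\le C\min\{\|g\|_2,N\|g\|_1\},\qquad
\Et\big|\A[g]-\Et\A[g]\big|\le C\big(N^{-1}\|g\|_2+N^{-1/2}\|g\|_*\big).
\end{equation}
Inside time integrals, these functions are always evaluated at $Z_t$.

For an odd kernel $K'$, put $\phi_t[K']=(\xi_t(z_1)-\xi_t(z_2))\cdot K'(y)$. Also put $\tilde K(x,x')=K(x-x')-E_t(x)$. Since $\log f$ is constant along characteristics and $\int\xi f\,dv=0$, symmetrisation yields
\begin{equation}\label{dS}
\frac{dS_t}{dt}=-\sum_i\xi_t(z_i)\cdot\frac1n\sum_{k\ne i}\tilde K(x_i,x_k)=-\U_t\big[\phi_t[K]\big](Z_t).
\end{equation}
Let $r_\nu=N^{-1+\nu\eta}$ for $0\le\nu\le\nu_*=29/(30\eta)$, and let $r_*=r_{\nu_*}=N^{-1/30}$. We split $K$ into a core, $\nu_*$ shells and a far field:
\begin{equation}\label{split}
K=(K-K^{1/N})+\sum_{\nu<\nu_*}K_\nu+K^{r_*},\qquad K_\nu=K^{r_\nu}-K^{r_{\nu+1}}.
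\end{equation}

The bound $|\xi_t(z_1)-\xi_t(z_2)|\le C\min\{1,|y|+|u|\}$ is used through the following remark.

\begin{remark}\label{Prem}
Let $(y_s,u_s)$ be the difference of the characteristics of \eqref{VP} that start from $z_1$ and $z_2$ at time $t$. For a time interval $I$ and $\delta>0$, put
\[
P_\delta=\delta^{-2}\int_I\min\{1,|y_s|+|u_s|\}\one_{|y_s|\le\delta}\,ds .
\]
Lemma \ref{pass} gives $P_\delta\le C/\delta$, and the bound on $\rho_s$ gives $\|P_\delta\|_*\le C|I|\delta$. Hence
\begin{equation}\label{PP}
\|P_\delta P_{\delta'}\|_*\le C|I|\min\{\delta/\delta',\delta'/\delta\}.
\end{equation}
By Lemma \ref{pass} and \eqref{pair}, the same bounds hold if the characteristics are computed with $E$ replaced by $0$.
\end{remark}

\subsection{The three-body estimate}

Let $D=\partial_t+\sum_{i=1,2}\{v_i\cdot\nabla_{x_i}+(E_t(x_i)+v_i\times B)\cdot\nabla_{v_i}\}$ be the derivative along pairs of characteristics.

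\begin{lemma}\label{three}
Let $g=g_t(z_1,z_2)$ be symmetric and $C^1$, with $g$, $\nabla_vg$ and $Dg$ bounded. Put $\alpha=\nabla_{v_1}\hat g$. Then
\begin{equation}\label{dU}
\frac d{dt}\U_t[g](Z_t)=\Big(\U_t[Dg]+\frac{N-2}n\,\U_t[\J g]+\cR_2[g]+\cR_3[g]\Big)(Z_t),
\end{equation}
where $\cR_2[g]=n^{-2}\sum_{i\ne j}\alpha(z_i,z_j)\cdot\tilde K(x_i,x_j)$, the linear operator $\J$ is bounded for each of the norms $\|\cdot\|_2$, $\|\cdot\|_\infty$ and $\|\cdot\|_*$, and
\begin{equation}\label{R3}
\Et|\cR_3[g]|\le C\min\Big\{N^{-1/6}\|\nabla_vg\|_2,\ N^{2/3}\|\nabla_vg\|_1,\ \|\nabla_vg\|_2^{2/3}\|\nabla_vg\|_1^{1/3}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ solves \eqref{VP}, the map $g\mapsto\hat g$ commutes with $D$. The left side of \eqref{dU} therefore equals
\[
\U_t[Dg]+\frac1{n^2}\sum_i\sum_{j,k\ne i}H(z_i,z_j,z_k),\qquad H=\alpha(z_1,z_2)\cdot\tilde K(x_1,x_3).
\]
The terms with $j=k$ form $\cR_2$. The function $H$ is centred in $z_2$ and in $z_3$. Integrating by parts in $v_1$,
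\[
H_1(z_2,z_3):=\int H\,f_t(dz_1)=-\int\hat g(z_1,z_2)\,\xi_t(z_1)\cdot\tilde K(x_1,x_3)\,f_t(dz_1).
\]
Set $\J g(z_2,z_3)=H_1(z_2,z_3)+H_1(z_3,z_2)$ and $\cR_3=n^{-2}\sum(H-H_1)(z_i,z_j,z_k)$, where the sum runs over distinct indices. This gives \eqref{dU}. By \eqref{tame}, the integral of $|\xi\cdot\tilde K|$ in either variable is bounded, so the bounds on $\J$ follow from Schur's test.

The term $\cR_3$ is linear in $K$. Let $\cR_3'$ and $\cR_3''$ be the contributions of $K^r$ and $K-K^r$, each with its own centring. The summands are centred in all three variables, so orthogonality and \eqref{tame} give $\Et|\cR_3'|\le C(Nr)^{-1/2}\|\alpha\|_2$. Conditionally on $(z_i,z_j)$, the sum over $k$ is a sum of independent centred variables, which gives $\Et|\cR_3'|\le C(N/r)^{1/2}\|\alpha\|_1$. Conditioning instead on $(z_i,z_k)$ and summing over $j$ gives $\Et|\cR_3''|\le CN^{1/2}r\|\alpha\|_2$. The triangle inequality gives $\Et|\cR_3''|\le CNr\|\alpha\|_1$.

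Now choose in turn $r=N^{-2/3}$, $r=N^{-1/3}$ and $Nr=(\|\alpha\|_2/\|\alpha\|_1)^{2/3}$, and use $\|\alpha\|_p\le2\|\nabla_vg\|_p$.
\end{proof}

\begin{remark}\label{Grem}
The relative motion of particles $1$ and $2$ in \eqref{IPS} is
\[
\dot y=u,\qquad \dot u=\tfrac2nK(y)+u\times B+G,\qquad G=\frac1n\sum_{k\ge3}\{K(x_1-x_k)-K(x_2-x_k)\}.
\]
Taming at $r=N^{-1/3}$ and conditioning as above gives $\Et[\,|G|\mid z_1,z_2]\le C\min\{1,|y|\}+CN^{-1/3}$.
\end{remark}

\subsection{The far field}

\begin{proposition}\label{far}
The variable $\int_0^\sigma\U_t[\phi_t[K^{r_*}]]\,dt$ is controlled.
\end{proposition}

\begin{proof}
For $t\le s$ put $\phi_{t,s}(z_1,z_2)=\phi_s[K^{r_*}](\Xi_{t,s}z_1,\Xi_{t,s}z_2)$, and let $g_{t,t'}=\int_t^{t'}\phi_{t,s}\,ds$. Then $D\phi_{t,s}=0$, $|\phi_{t,s}|\le CN^{1/15}$ and $|\nabla\phi_{t,s}|\le CN^{1/10}$. By \eqref{dU} and Fubini's theorem, the variable in the statement equals
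\begin{equation}\label{farid}
\U_0[g_{0,\sigma}](Z_0)+\frac{N-2}n\int_0^\sigma\U_t[\J g_{t,\sigma}]\,dt+\iint_{0\le t\le s\le\sigma}(\cR_2+\cR_3)[\phi_{t,s}](Z_t)\,dt\,ds .
\end{equation}

With the notation of Remark \ref{Prem} for $I=[0,T]$, we have $|g_{t,t'}|\le CT+C\sum_\delta P_\delta$, where $\delta\in[r_*,1]$ is dyadic. Thus $\|g_{t,t'}\|_*\le CT$, and $\|g_{t,t'}\|_2^2\le CT\log N$ by \eqref{PP}. Apply Lemma \ref{GLZ} with $x=10\log N$ to the points $t'$ of a grid of mesh $N^{-2}$. The Lipschitz constants in $t'$ are at most $CN^{16/15}$, so
\[
\sup_{t'\in[t,T]}\big(|\U_t[g_{t,t'}]|+|\U_t[\J g_{t,t'}]|\big)\le C\sqrt T\log N
\]
outside a set of $\mathsf P_t$-probability $CN^{-8}$. The left side never exceeds $CN^2$. Hence the first two terms of \eqref{farid} are bounded by $C\sqrt T\log N+\err$.

By \eqref{R3}, $\Et|\cR_3[\phi_{t,s}]|\le CN^{-1/15}$, so this term is negligible. Next, $\cR_2[\phi_{t,s}]=\A[H]$ with $|H|\le CN^{1/10}(1+|y|^{-2})$. We bound the part $|y|\le N^{-1/2}$ in $L^1$ and apply \eqref{Ubound} to the rest. This gives $\Et|\cR_2-\Et\cR_2|\le CN^{-2/5}$. Finally, integration by parts and symmetry give
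\[
\Et\cR_2[\phi_{t,s}]=-\frac Nn\iint\phi_{t,s}\Big(\frac12\phi_t[K]-\xi_t(z_1)\cdot E_t(x_1)\Big)f_t(dz_1)f_t(dz_2).
\]
Pulling back to time $0$ along the characteristics, and summing over dyadic $\delta$ and $\delta'$,
\[
\iint_{t\le s\le T}\big|\Et\cR_2[\phi_{t,s}]\big|\,dt\,ds\le C\Big\|\Big(T+\sum_{r_*\le\delta\le1}P_\delta\Big)\Big(T+\sum_{\delta'\le1}P_{\delta'}\Big)\Big\|_1\le CT\log N
\]
by \eqref{PP}. Thus \eqref{farid} is bounded in absolute value by $C\sqrt T\log N+\err$, for every field.
\end{proof}

\section{Averaging over the field and close encounters}\label{s5}

\subsection{Time windows}

Fix a small window length $\tau=2^{-l}\ge N^{-3/8}$ and put $t_m=m\tau$. Let $\Em$ and $\mathbf P_m$ denote integration over $(\omega_{l,m'})_{m'\ge m}$, with $Z_0$ and all other coefficients fixed. The objects $Z_{t_m}$, $f_{t_m}$ and $\one_{t_m\le\sigma}$ are constants for $\Em$.

Within a window we predict the relative motion of a pair using the magnetic force alone. Starting from $(y,u)$ at time $t$, set
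\begin{equation}\label{model}
u_s=R_{t,s}u,\qquad y_s=y+Q_{t,s}u,\qquad Q_{t,s}=\int_t^sR_{t,s'}\,ds',
\end{equation}
where the rotation $R_{t,s}$ is defined by $\partial_su_s=u_s\times B(s)$ and $u_t=u$. From now on $(y_s,u_s)$ has this meaning. Note that $|u_s|=|u|$ and $R_{t,s}=\mathrm{Id}+O(s-t)$.

Take $t=t_m$ and $\omega=\omega_{l,m}$. Let $c(s)$ be the value of $Q_{t_m,s}u$ when $\omega$ is replaced by $0$, so that $|\dot c-u|\le C\tau|u|$ and $|\ddot c|\le C|u|$ on $[t_m,t_{m+3}]$. We have $R_{t_m,s}u=u+u\times\int_{t_m}^sB+O(\tau^2|u|)$ and $\int\psi=0$. Therefore
\begin{equation}\label{lin}
Q_{t_m,s}u=c(s)+\lambda\,u\times\omega+O(\tau^3|u|)\quad\text{for }s\in[t_{m+1},t_{m+3}],\qquad \lambda=\frac{\varepsilon\tau^{2+\eta}}{2\pi}.
\end{equation}
In particular $\lambda^{-1}\preceq\tau^{-2}$.

\begin{lemma}\label{spread}
Let $u\ne0$ and $\delta>0$.

\noindent\textnormal{(A)} $\mathbf P_m\big(|y_s|\le\delta\text{ for some }s\in[t_{m+1},t_{m+3}]\big)\le C(\delta+\tau^3|u|)^2/(\lambda|u|)^2$.

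\noindent\textnormal{(B)} The image of $\one_{[t_{m+1},t_{m+2}]}ds\otimes\mathbf P(d\omega)$ under $(s,\omega)\mapsto c(s)+\lambda u\times\omega$ has a density $p$ with $\|p\|_\infty\le C\lambda^{-2}|u|^{-3}$ and total variation $\int|\nabla p|\le C\tau/(\lambda|u|)$.
\end{lemma}

\begin{proof}
The projection of $\omega$ on a plane has density $\frac3{2\pi}(1-|x|^2)_+^{1/2}$. Hence $\lambda u\times\omega$ has a density $q$ on $u^\perp$ with $\|q\|_\infty\le C(\lambda|u|)^{-2}$ and $\int|\nabla q|\le C/(\lambda|u|)$.

(A) On the event in question, $|y+c(s)+\lambda u\times\omega|\le\delta':=\delta+C\tau^3|u|$. The component along $u$ confines $s$ to an interval of length $C\delta'/|u|$ that does not depend on $\omega$. Hence $\lambda u\times\omega$ lies in a fixed disc of radius $C\delta'$.

(B) Split vectors into components parallel and orthogonal to $u$, and define $s$ by $c^\parallel(s)=x^\parallel$. Then
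\[
p(x)=\one_{[t_{m+1},t_{m+2}]}(s)\,q(x^\perp-c^\perp(s))/\dot c^\parallel(s).
\]
This gives the uniform bound and the bound on the orthogonal derivatives. In the parallel derivative, the three factors contribute at most $C/|u|$, $C\tau^2/(\lambda|u|)$ and $C\tau/|u|$. The claim follows since $\lambda\le\tau$.
\end{proof}

\subsection{Close encounters}

The core of the kernel, and the effect of a pair on its own corrector, will both be bounded by
\[
W(y,u)=\frac{\la u}{|y|^2|L|}\one_{|y|\le1}.
\]
Here we cannot afford to lose the factor $N^\eta$ of Lemma \ref{dom}.

\begin{proposition}\label{close}
The variable $\int_0^\sigma\A[W]\,dt$ is controlled.
\end{proposition}

\begin{proof}
Put $\ell=N^{-3/5}$ and $\kappa_0=N^{-1}(\log N)^{-1/4}$. Below, $\kappa$ runs over the $O(\log N)$ numbers $2^k\kappa_0\le2$ with $k\ge0$.
\smallskip

\noindent\emph{Step 1: distances $|y|\ge\ell$.}
Write $W=|y|^{-3}V\one_{|y|\le1}$ with $V=\la u|y|/|L|$, and note that $\sup_y\int V^{3/2}\la u^{-12}du<\infty$. The part of $W\one_{|y|\ge\ell}$ where $V>N^{1/20}$ thus has $L^1$ norm at most $CN^{-1/40}\log N$. The remaining part $W'$ satisfies $\|W'\|_1\le C\log N$, $\|W'\|_*\preceq N^{1/20}$ and $\|W'\|_2\le CN^{1/20}\ell^{-3/2}=CN^{19/20}$. By \eqref{Ubound},
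\begin{equation}\label{W1}
\int_0^\sigma\A[W\one_{|y|\ge\ell}]\,dt\le CT\log N+\err .
\end{equation}

\noindent\emph{Step 2: reduction to an incoming flux.}
Let $\vartheta\in[0,\pi]$ be the angle between $y$ and $u$, and let $\mathcal E=(1+|u|^2+4/(n|y|))^{1/2}$. Under the two-body motion $\dot y=u$, $\dot u=\frac2nK(y)$, both $L$ and $\mathcal E$ are conserved. Moreover $u\cdot\nabla_y\vartheta=-|L|/|y|^2$ and, because the force is repulsive, $K(y)\cdot\nabla_u\vartheta\le0$. Define
\begin{gather*}
w_\kappa=\mathcal E\,(1+\vartheta)\,\zeta(L/\kappa)\,\zeta(y/\ell),\qquad
d_\kappa=\la u\frac{|L|}{|y|^2}\one_{|L|\le\kappa,\ |y|\le\ell},\\
h^0_\kappa=\la u\,\zeta(L/\kappa)\,\big(u\cdot\nabla_y[\zeta(y/\ell)]\big)_+ .
\end{gather*}
Almost surely no relative velocity ever vanishes, since this condition has codimension three. Along the motion of Remark \ref{Grem} we therefore have
\[
\frac{dw_\kappa}{dt}\le-d_\kappa+Ch^0_\kappa+|u\times B+G|\,|\nabla_uw_\kappa| .
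\]
For fixed $u$, the set $\{|L|\le2\kappa,\ |y|\le2\ell\}$ has volume at most $C\ell\min\{\kappa^2/|u|^2,\ell^2\}$. On this set $|\nabla_uw_\kappa|\le C\mathcal E(|u|^{-1}+\ell/\kappa)$. We have $\mathcal E\le C\la u+C(N|y|)^{-1/2}\one_{|y|\le1/N}$, and the last term has integral $CN^{-3}\le C\ell\kappa^2$. Consequently
\[
\|w_\kappa\|_1+\|\la u\nabla_uw_\kappa\|_1\preceq\kappa^2(\ell+\ell^2/\kappa)\preceq\kappa^2N^{-1/5}.
\]
Also $\int h^0_\kappa\,dy\le C\kappa^2\la u/|u|$. Hence $h_\kappa:=h^0_\kappa\,\chi(N^\eta|u|)\,\zeta(N^{-\eta}u)$ satisfies $\|h^0_\kappa-h_\kappa\|_1\le C\kappa^2N^{-2\eta}$. Remark \ref{Grem} and Lemma \ref{dom} now give
\begin{equation}\label{lyap}
\sup_{t\le\sigma}\A[w_\kappa](Z_t)+\int_0^\sigma\A[d_\kappa]\,dt\le C\int_0^\sigma\A[h_\kappa]\,dt+\kappa^2\err .
\end{equation}

\noindent\emph{Step 3: prediction of the flux.}
Take the dyadic window length $\tau\in[N^{-3/8},2N^{-3/8})$. For $t\in[t_m,t_{m+1})$ let
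\[
\Gamma_t(y,u)=\int_t^{t_{m+2}}h_\kappa(y_s,u_s)\,ds .
\]
At time $t_m$ this function jumps by $\Gamma^\kappa_m=\int_{t_{m+1}}^{t_{m+2}}h_\kappa(y_s,u_s)\,ds$. Between jumps, along the true motion,
\begin{equation}\label{dGamma}
\frac{d\Gamma_t}{dt}=-h_\kappa+\big(\tfrac2nK(y)+G\big)\cdot\nabla_u\Gamma_t .
\end{equation}
The Lipschitz function $h_\kappa$ is supported in
\[
\mathcal S=\{\ell\le|y|\le2\ell,\ |L|\le2\kappa,\ y\cdot u\le0,\ N^{-\eta}\le|u|\le2N^\eta\}.
\]
Its differential satisfies $|dh_\kappa|\preceq\ell^{-1}\one_{\mathcal S}\,(|du|+|dy|/\ell+|dL|/\kappa)$. Put $\Gamma^*=\ell^{-1}\int_t^{t_{m+2}}\one_{\mathcal S}(y_s,u_s)\,ds$, so that $\|\Gamma^*\|_1\preceq\tau\kappa^2$.

We have $|\nabla_u\Gamma_t|\preceq\tau N\,\Gamma^*$, and $|y|\preceq\tau$ on the support of $\Gamma^*$. By Remark \ref{Grem},
\[
\Et|G\cdot\nabla_u\Gamma_t|\preceq N^{2/3}\tau^2\kappa^2\preceq\kappa^2N^{-1/12}.
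\]

For the term with $K(y)$, shift time so that $t=0$, and suppose that $(y_s,u_s)\in\mathcal S$. Since $y=y_s-su_s+O(s^2|u|)$ and $y_s\cdot u_s\le0$, we have $|y|\ge\frac12\max\{|y_s|,s|u|\}\ge\ell/2$. The derivative $y\cdot\nabla_u$ sends $u_s$ to a vector of length $|y|$, and $y_s$ to one of length at most $s|y|\preceq|y|^2$. It sends $y_s\times u_s$ to
\[
Q_{0,s}y\times u_s+y_s\times R_{0,s}y=s\,y\times u+s\,u\times y+O(s^2|y||u|+s|y||y_s|),
\]
which has length $\preceq|y|^3$ because the leading terms cancel. Therefore
\[
\big\|\tfrac2nK\cdot\nabla_u\Gamma_t\big\|_1\preceq\Big(\frac1{N\ell^2}+\frac1{N\kappa}\Big)\|\Gamma^*\|_1\preceq\kappa^2N^{-7/40}.
\]
We integrate \eqref{dGamma} and use $\Gamma_\sigma\ge0$ and $\|\Gamma_0-\Gamma^\kappa_0\|_1\le C\tau\kappa^2$. This gives
\begin{equation}\label{flux}
\kappa^{-2}\int_0^\sigma\A[h_\kappa]\,dt\le\sum_mX^\kappa_m+\err,\qquad X^\kappa_m:=\one_{t_m\le\sigma}\,\kappa^{-2}\A[\Gamma^\kappa_m](Z_{t_m}).
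\end{equation}

\noindent\emph{Step 4: averaging.}
Write $\Gamma=\Gamma_m^\kappa$. Lemma \ref{pass} gives $\Gamma\le C\la u$. Hence, for $k=1,2$, we have $\|\Gamma^k\|_1\le C\tau\kappa^2$ and $\|\Gamma^k\|_*\preceq\tau\kappa^2$.

If $(y_s,u_s)\in\mathcal S$ for some $s\in[t_{m+1},t_{m+2}]$, then at time $s'=s-y_s\cdot u_s/|u|^2\in[t_{m+1},t_{m+3}]$ we have $|y_{s'}|\le C(\kappa+\ell^2)/|u|\preceq\kappa$. Since $\tau^3\le\kappa$, Lemma \ref{spread}(A) gives $\Em\Gamma^k\preceq\kappa^2\tau^{-4}$ pointwise. Thus
\[
N^{-1}\|\Em\Gamma^k\|_2\preceq N^{-1}\kappa^2\tau^{-3/2}\le\tau\kappa^2N^{-1/16}.
\]
By \eqref{Ubound}, $(\tau\kappa^2)^{-1}\A[\Em\Gamma^k]$ is bounded by a constant plus a negligible function. Put $X_m=\sum_\kappa X_m^\kappa$. The case $k=1$ gives
\begin{equation}\label{Xmean}
\sum_m\Em X_m\le(CT+\err)\log N,\qquad \E\Em X^\kappa_m\le C\tau .
\end{equation}
Next, $\A[\Gamma]^2$ equals $n^{-2}\A[\Gamma^2]$ plus off-diagonal terms whose $\mathsf E_{t_m}$-mean is at most $C\|\Gamma\|_*^2\preceq\tau^2\kappa^4$. The case $k=2$ therefore gives $\E\Em(X^\kappa_m)^2\le C\tau(N\kappa)^{-2}+C\tau^{3/2}$. By Minkowski's inequality, $\E\Em X_m^2\le C\tau(\log N)^{1/2}$.

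The numbers $\E X_m^{\kappa_0}$ and $\E X_m^2$ are functions of the field that do not involve $\omega_{l,m'}$ for $m'\ge m+2$. By Lemma \ref{dom} they are $\preceq\tau$ for every field. We apply the Azuma--Hoeffding inequality separately to even and to odd $m$. Outside a set of fields of probability $CN^{-2}$, this gives
\begin{equation}\label{quench}
\E\sum_mX_m^{\kappa_0}\le C,\qquad \E\sum_mX_m^2\le C(\log N)^{1/2}.
\end{equation}
Thus $\sum_mX_m^2$ is controlled, by Markov's inequality. The sum $\sum_m(X_m\wedge1)$ is controlled by \eqref{Xmean} and Lemma \ref{mart}. Since $X_m\le X_m\wedge1+X_m^2$, so is $\sum_mX_m$.
\smallskip

\noindent\emph{Step 5: conclusion.}
If some pair has $|y|\le\ell$ and $|L|\le\kappa_0$ at a time $t\le\sigma$, then $n^2\A[w_{\kappa_0}](Z_t)\ge1$. By \eqref{lyap}, \eqref{flux} and \eqref{quench}, this event has $\PP$-probability at most $C(N\kappa_0)^2=C(\log N)^{-1/2}$. For $|y|\le\ell$ and $\kappa_0<|L|\le1$ we have $W\le4\sum_\kappa\kappa^{-2}d_\kappa$. The part of $W$ with $|y|\le\ell$ and $|L|>1$ has $L^1$ norm at most $C\ell$. Outside the above event, \eqref{W1}, \eqref{lyap} and \eqref{flux} therefore give
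\[
\int_0^\sigma\A[W]\,dt\le(CT+\err)\log N+C\sum_mX_m .\qedhere
\]
\end{proof}

\section{The shells and the proof of Propagation of Chaos}\label{s6}

Fix $\nu<\nu_*$, and write $r=r_\nu$ and $r'=2r_{\nu+1}\preceq r$. The odd kernel $K_\nu$ is supported in $\{r\le|y|\le r'\}$, where $|K_\nu|\le|y|^{-2}$ and $|\nabla K_\nu|\le C|y|^{-3}$. Let $\tau$ be the smallest dyadic number with $\tau\ge\max\{r^{5/12},N^{-3/8}\}$. Considering the two cases of the maximum separately, we find
\begin{equation}\label{scales}
\begin{gathered}
\tau\le2N^{-1/72},\qquad \tau^3/8\le r\le\tau^{12/5},\\
\min\{\tau^{5/2}/r,\ N\tau^3\}\le C\tau^{1/10},\qquad \min\{\tau^{5/3}r^{-2/3},\ N^{2/3}\tau^2\}\le C\tau^{1/15}.
\end{gathered}
\end{equation}
For an interval $I\subset[t,t+2\tau]$, and with $y_s$ as in \eqref{model}, define
\[
\Psi_{t,I}(y,u)=\int_IK_\nu(y_s)\,ds,\qquad g_{t,I}=(\xi_t(z_1)-\xi_t(z_2))\cdot\Psi_{t,I}.
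\]
The function $g_{t,I}$ is symmetric because $K_\nu$ is odd. The corrector is $g_t=g_{t,[t,t_{m+2}]}$ for $t\in[t_m,t_{m+1})$. At time $t_m$ it jumps by $\gamma_m=g_{t_m,[t_{m+1},t_{m+2}]}$. Between jumps $Dg_t=-\phi_t[K_\nu]+e_t$, where, with $\Psi=\Psi_{t,[t,t_{m+2}]}$,
\begin{equation}\label{et}
e_t=D(\xi(z_1)-\xi(z_2))\cdot\Psi+(\xi(z_1)-\xi(z_2))\cdot\big((E(x_1)-E(x_2))\cdot\nabla_u\big)\Psi .
\end{equation}

\subsection{Bounds on the corrector}

\begin{lemma}\label{norms}
\textnormal{(A)} Every $g=g_{t,I}$ satisfies
\begin{gather*}
\|g\|_\infty\le C/r,\qquad \|g\|_*\preceq\tau r,\qquad \|g^2\|_*\le C\tau\log N,\\
\|\nabla_vg\|_\infty\preceq\tau r^{-2},\qquad \|\nabla_vg\|_1\preceq\tau^2 .
\end{gather*}
\textnormal{(B)} The functions $\U_t[e_t]$, $\U_t[\J g_t]$ and $\cR_3[g_t]$ are negligible.

\noindent\textnormal{(C)} There is a constant $C_1$ such that $\mathsf P_t(|\U_t[g_{t,I}]|>C_1)\le CN^{-100}$. Moreover, $\sup_{t\le\sigma}|\U_t[g_t](Z_t)|\le C_1+\err$.
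\end{lemma}

\begin{proof}
(A) Since $|y|+|u|\le C(|y_s|+|u_s|)$, we have $|g|\le C\sum_\delta P_\delta$, where $\delta\in[r,2r']$ is dyadic. The first three bounds thus follow from Remark \ref{Prem}. Lemma \ref{pass} and Fubini's theorem give
\begin{equation}\label{Psi}
\begin{gathered}
|\Psi|\preceq\min\Big\{\frac\tau{r^2},\frac1{r|u|}\Big\},\qquad \int|\Psi|\,dy\preceq\tau r,\\
(|y|+|u|)|\nabla_u\Psi|\preceq\frac\tau{r^2},\qquad\int|\nabla_u\Psi|\,dy\preceq\tau^2,
\end{gathered}
\end{equation}
and these imply the bounds on $\nabla_vg$.

(B) By \eqref{Psi}, the first term of \eqref{et} has $L^2$ norm $\preceq\tau^{1/2}$. In the second term, $|E(x_1)-E(x_2)|\le C|y|\preceq\tau\la u$ on the support of $\Psi$. Its $L^1$ norm is therefore $\preceq\tau^3$, and its $L^2$ norm is $\preceq\tau^{5/2}/r$. By \eqref{Ubound} and \eqref{scales}, $\Et|\U_t[e_t]|\preceq\tau^{1/10}$. Next, $\|\J g_t\|_2\preceq\tau^{1/2}$. Finally $\|\nabla_vg_t\|_2\preceq\tau^{3/2}/r$, so \eqref{R3} and \eqref{scales} give $\Et|\cR_3[g_t]|\preceq\tau^{1/15}$.

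(C) Put $M=N\tau^{1/4}$ and $g'=g\one_{|g|\le M}$. Lemma \ref{GLZ} with $x=100\log N$ gives $|\U_t[g']|\le1$ outside a set of probability $CN^{-100}$.

Join $i$ and $j$ by an edge if $|g(z_i,z_j)|>M$. Since $\|g\|_\infty\le CN$ and $N\|g-g'\|_*\le N\|g^2\|_*/M\le1$, we have $|\U_t[g-g']|\le C(1+\#\text{edges})$. Also $\|\one_{|g|>M}\|_*\le CN^{-2}\tau^{1/2}\log N$. A forest with $k$ edges and no isolated vertex has at most $2k$ vertices. Integrating out its leaves one at a time shows that the graph contains such a forest with probability at most $C_k(\tau^{1/2}\log N)^k$. This is at most $CN^{-100}$ for a large numerical $k$. If there is no such forest, the graph has at most $2k^2$ edges. This proves the first claim.

Write $U(t)=\U_t[g_t](Z_t)$. Then
\[
\sup_{t\le\sigma}(|U(t)|-C_1)_+\le\sum_{t_m\le\sigma}(|U(t_m)|-C_1)_++\int_0^\sigma\one_{|U|>C_1}|\dot U|\,dt .
\]
We have $|U|\le CN^2$. Since $K\in L^{4/3}_{\rm loc}$, the right side of \eqref{dU} has norm at most $CN^4$ in $L^{4/3}(f_t^{\otimes N})$. Lemma \ref{dom} and H\"older's inequality give the second claim.
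\end{proof}

A direct bound on $\cR_2$ would be of order $(\log N)^2$, which is too large. The homogeneity of the Coulomb force removes one logarithm.

\begin{lemma}\label{self}
One has $|\cR_2[g_t]|\le C\A[W]+H_t$ with $H_t$ negligible.
\end{lemma}

\begin{proof}
The centring terms in $\alpha$ and $\tilde K$ contribute at most $C\|\nabla_vg_t\|_1$ in $L^1$. Up to these terms, $\cR_2[g_t]=\A[\Sigma]$, where
\[
\Sigma=K(y)\cdot(\nabla_{v_1}-\nabla_{v_2})g_t .
\]
It suffices to show that $|\Sigma|\le CW$ up to terms of $L^1$ norm $\preceq\tau$. By Lemma \ref{norms}(A), we may discard the regions $|y|\le N^{-4}$ and $|y|\ge1$. We may also discard $|u|\le|y|$: there $\Sigma\ne0$ forces $|y|\le2r'$, and the $L^1$ norm is $\preceq\tau r^2$. In the remaining region,
\begin{equation}\label{Sig}
|\Sigma|\le C|y|^{-2}|\Psi|+C|y|^{-3}|u|\,|(y\cdot\nabla_u)\Psi| .
\end{equation}

Shift time so that $\Psi=\int_0^hK_\nu(y_s)\,ds$ with $h\in[\tau,2\tau]$. From $y=y_s-Q_{0,s}u$ we get
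\[
Q_{0,s}y=s\,y_s-s^2u_s+O(s^2|y_s|+s^3|u|).
\]
Put $K^\sharp(y)=(y\cdot\nabla)K_\nu(y)+2K_\nu(y)$. Integrating by parts in $s$,
\[
(y\cdot\nabla_u)\Psi=\int_0^hs\,K^\sharp(y_s)\,ds-h^2K_\nu(y_h)+O\Big(\int_0^h(s^2|y_s|+s^3|u|)\,|\nabla K_\nu(y_s)|\,ds\Big).
\]
Fix $y$. The map $u\mapsto y_s$ has Jacobian at least $s^3/2$. The integral of the last two terms against $\la u^{-11}du$ is therefore
\[
\preceq\frac r\tau+\int_0^h\big(s^2\min\{rs^{-3},r^{-2}\}+1\big)\,ds\preceq\tau .
\]
Integration against $|y|^{-3}dy$ costs only a factor $C\log N$, so these terms can be discarded.

Let $O_\delta=\delta^{-2}\int_0^h\one_{|y_s|\le\delta}\,ds$, so that $O_\delta\le C/(\delta|u|)$ and $\int O_\delta\,dy\le C\tau\delta$. Let $\delta$ run over the dyadic numbers in $[r,2r']$. Then $|\Psi|\le C\sum_\delta O_\delta$. Since $(y\cdot\nabla)K+2K=0$, the kernel $K^\sharp$ is supported where $|y|$ is comparable to $r$ or to $r'$. Hence $|K^\sharp|\le C\sum\delta^{-2}\one_{|y|\le\delta}$, with only two values of $\delta$ in the sum. If $|y_s|\le\delta$, then $s|u|\le2(|y|+\delta)$. What remains of \eqref{Sig} is thus bounded by
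\[
C|y|^{-2}\sum_\delta O_\delta+C|y|^{-3}|u|^{-1},
\]
and the last term is at most $CW$.

If $\delta|u|\le|y|^2$, then $|y|^{-2}O_\delta\le O_\delta/(\delta|u|)$, which has $L^1$ norm at most $C\tau$. Suppose instead that $\delta|u|>|y|^2$ and $O_\delta\ne0$. We claim that $|L|\le C\delta|u|$. This is clear if $|y|\le\delta$. Otherwise there is $s$ with $|y_s|\le\delta$ and $s|u|\le4|y|$, and then
\[
|L|=|(y_s-Q_{0,s}u)\times u|\le\delta|u|+Cs^2|u|^2\le C\delta|u| .
\]
The sum of $O_\delta\le C/(\delta|u|)$ over these values of $\delta$ is therefore at most $C/|L|$.
\end{proof}

\subsection{The jumps of the corrector}

\begin{lemma}\label{jumps}
Let $U_m=\one_{t_m\le\sigma}\,\U_{t_m}[\gamma_m](Z_{t_m})$. Then $\sum_mU_m$ is controlled.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_m$, $t=t_m$ and $I=[t_{m+1},t_{m+2}]$.
\smallskip

\noindent\emph{Step 1: the conditional mean.}
Define $\gamma^\circ$ like $\gamma$, with $Q_{t,s}u$ replaced by $c(s)+\lambda u\times\omega$. Every convex combination of these two curves has velocity $u+O(\tau|u|)$. It therefore spends time at most $\min\{\tau,Cr'/|u|\}$ in a ball of radius $r'$. On the relevant supports, $|\xi(z_1)-\xi(z_2)|\le C(|u|+r')$. By \eqref{lin} and the mean value theorem,
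\[
|\gamma-\gamma^\circ|\preceq\tau^3|u|r^{-2},\qquad\|\la u(\gamma-\gamma^\circ)\|_1\preceq\tau^4,\qquad\|\gamma-\gamma^\circ\|_2\preceq\tau^{7/2}/r .
\]
By \eqref{Ubound} and \eqref{scales}, $\Et|\U_t[\gamma-\gamma^\circ]|\preceq\tau^{11/10}$.

Averaging over $\omega$ turns the time integral in $\gamma^\circ$ into $\int K_\nu(x)\,p(x-y)\,dx$, with $p$ as in Lemma \ref{spread}(B). This is $\preceq r\tau^{-4}|u|^{-3}$ pointwise. The taming preserves oddness, so $\int K_\nu=0$, and the $L^1(dy)$ norm of the same expression is at most
\[
\int|x||K_\nu(x)|\,dx\int|\nabla p|\preceq\frac{r^2}{\tau|u|}.
\]
The region $|u|\le r$ contributes $\preceq r^4$ to $\|\Em\gamma^\circ\|_2^2$, since there $|y|\preceq r$ and $|\gamma^\circ|\preceq1/r$. Hence
\[
\|\Em\gamma^\circ\|_2^2\preceq r^4+r^3\tau^{-5}\int|u|^{-2}\la u^{-12}du\preceq\tau^{11/5}.
\]
So $\tau^{-1}\Em\U_t[\gamma]$ is negligible, and $\sum_m|\Em U_m|\le\err$.
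\smallskip

\noindent\emph{Step 2: the conditional variance.}
Lemma \ref{spread}(A) and \eqref{scales} give $\Em|\gamma|\preceq r\tau^{-4}\la u^2|u|^{-2}$. Combining this with $\int|\Psi|\,dy\preceq\tau r$, we get
\begin{equation}\label{over}
\big\|\Em|\gamma|\big\|_2^2\preceq r^2\tau^{-3}\le\tau^{9/5}.
\end{equation}
Let $\gamma'$ be a copy of $\gamma$ that is independent of it under $\mathbf P_m$, and put $\beta(z_1)=\int\hat\gamma\,\hat\gamma'\,f_t(dz_2)$. Lemma \ref{norms}(A) gives $|\beta|\preceq\tau$ and $|\hat\gamma-\gamma|\preceq\tau r$. Together with \eqref{over}, this yields $\Em\int\beta^2f_t\preceq\tau^{14/5}$.

Now expand
\[
\Em\,\U_t[\gamma]^2=\frac1{n^2}\sum_{i<j}\sum_{i'<j'}\Em\big[\hat\gamma(z_i,z_j)\,\hat\gamma(z_{i'},z_{j'})\big].
\]
There are three kinds of terms.
\begin{itemize}
\item If the pairs are disjoint, the summand is centred in all four variables, and its squared $L^2$ norm is $\Em(\int\beta f_t)^2$.
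\item If they share exactly one index $i$, we condition on $z_i$. The summand is then centred in the other two variables, and its squared $L^2$ norm is $\Em\beta(z_i)^2$.
\item The terms with equal pairs sum to at most $2\A[\Em\gamma^2]+C\sup\|\gamma\|_*^2$, the supremum being over fields.
\end{itemize}
By orthogonality, the first two kinds have total $L^1$ norm at most $C(\Em\int\beta^2f_t)^{1/2}\preceq\tau^{7/5}$. For the third kind, $\|\Em\gamma^2\|_*\le C\tau\log N$, while \eqref{over} and $|\gamma|\le C/r$ give
\[
N^{-1}\|\Em\gamma^2\|_2\preceq N^{-1}\tau^{-3/2}\le\tau N^{-1/16}.
\]
By \eqref{Ubound}, $\tau^{-1}\Em\,\U_t[\gamma]^2$ is bounded by $C\log N$ plus a negligible function. Hence $\sum_m\Em U_m^2\le CT\log N+\err$.
\smallskip

\noindent\emph{Step 3: truncation.}
Put $Y_m=U_m\one_{|U_m|\le C_1}$. By Lemmas \ref{dom} and \ref{norms}(C), $\E|U_m-Y_m|\le CN^{-90}$ for every field. Therefore $\sum_m(|U_m-Y_m|+\Em|U_m-Y_m|)\le\err$. Steps 1 and 2 now show that Lemma \ref{mart} applies to $(Y_m)$.
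\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
(A) Insert \eqref{split} into \eqref{dS} and integrate over $[0,\sigma]$. The far field is controlled by Proposition \ref{far}.

For the core, $|y|\le2/N$ implies $N\le2|u|/|L|$. Hence $N|\phi_t[K-K^{1/N}]|\le CW$. Also $\|\phi_t[K-K^{1/N}]\|_*\le C/N$ by \eqref{tame}. It follows that
\[
\big|\U_t[\phi_t[K-K^{1/N}]]\big|\le C\A[W]+C,
\]
and the core is controlled by Proposition \ref{close}.

For each shell, \eqref{dU} gives
\begin{align*}
\int_0^\sigma\U_t[\phi_t[K_\nu]]\,dt={}&\U_0[g_{0,[0,\tau]}](Z_0)-\U_\sigma[g_\sigma](Z_\sigma)+\sum_mU_m\\
&+\int_0^\sigma\Big(\U_t[e_t]+\frac{N-2}n\,\U_t[\J g_t]+\cR_3[g_t]\Big)dt+\int_0^\sigma\cR_2[g_t]\,dt .
\end{align*}
By \eqref{Ubound} and Lemma \ref{norms}, the first, second and fourth terms are bounded by $C_1+\err$ in total. The third is controlled by Lemma \ref{jumps}, and the last by Lemma \ref{self} and Proposition \ref{close}. The number of shells does not depend on $N$, so $S_\sigma$ is controlled. Taking $a=\eta/2$ fixes $T$ and proves (A).
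\smallskip

(B) We may assume that $\PP(\mathcal G_N)\ge1/2$. The law of $Z_t$ conditioned on $\mathcal G_N$ is exchangeable, and by Lemma \ref{dom} its density is at most $2N^\eta f_t^{\otimes N}$. Its relative entropy with respect to $f_t^{\otimes N}$ is therefore at most $\log(2N^\eta)$. By superadditivity of relative entropy and Pinsker's inequality, its $k$-particle marginal lies within $C(k\log N/N)^{1/2}$ of $f_t^{\otimes k}$ in $L^1$. Removing the conditioning costs at most $2\PP(\mathcal G_N^c)$.
\smallskip

(C) The first bound follows from Hoeffding's inequality and Lemma \ref{dom}. For the second, $E$ is Lipschitz, so Gr\"onwall's lemma gives
\[
\sup_{s\le T}|z_i(s)-\Xi_{0,s}z_i(0)|\le C\int_0^T\Big|\frac1n\sum_{k\ne i}\tilde K(x_i,x_k)\Big|\,dt .
\]
Conditioning on $z_i$ and using \eqref{tame} with $r=N^{-1/3}$ shows that the integrand has $\Et$-mean at most $CN^{-1/3}$. Since $\sigma=T$ on $\mathcal G_N$, Lemma \ref{dom} completes the proof.
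\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\subsection*{Concentration inequalities}

The next statement is the exponential inequality for canonical $U$-statistics of order two \cite{GLZ,HRB}, applied to $\hat g/n$. We have bounded the operator norm of $\hat g$ on $L^2(f_t)$ by $4\|g\|_*$.

\begin{lemma}[Gin\'e--Lata{\l}a--Zinn inequality]\label{GLZ}
There is a numerical constant $C$ such that, for every bounded symmetric $g$ and every $x\ge1$,
\[
\mathsf P_t\Big(|\U_t[g]|>C\big\{\|g\|_2\,x^{1/2}+\|g\|_*\,x+N^{-1/2}\|g^2\|_*^{1/2}x^{3/2}+N^{-1}\|g\|_\infty\,x^2\big\}\Big)\le Ce^{-x}.
\]
\end{lemma}

The following is a form of Freedman's inequality \cite{Fr}.

\begin{lemma}\label{mart}
Let $Y_m$, $0\le m\le T/\tau$, be functions of $Z_0$ and of the coefficients of the field. Assume that $|Y_m|\le C$ and that $Y_m$ does not involve $\omega_{l,m'}$ for $m'\ge m+2$. If
\[
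\sum_m\big(|\Em Y_m|+\Em Y_m^2\big)\le(CT+\err)\log N,
\]
then $\sum_mY_m$ is controlled.
\end{lemma}

\begin{proof}
The variables $\Delta_m=Y_m-\Em Y_m$ form martingale differences along even $m$, and also along odd $m$. For $\mu>0$ we have $\Em e^{\pm\mu\Delta_m}\le\exp(C_\mu\Em Y_m^2)$. Apply Markov's inequality to the four resulting exponential supermartingales. Outside an event of $\PP\otimes\mathbf P$-probability $4N^{-4}$,
\[
\Big|\sum_m\Delta_m\Big|\le\frac8\mu\log N+\frac{C_\mu}\mu\sum_m\Em Y_m^2 .
\]
Outside a set of fields of probability $4N^{-2}$, this exceptional event has $\PP$-probability at most $N^{-2}$. Given $a$, choose $\mu=32/a$, then choose $T$ small, and apply Markov's inequality to $\err$.
\end{proof}

\subsection*{A passage-time estimate}

\begin{lemma}\label{pass}
Let $\dot y=u$ and $|\dot u|\le C_0(|y|+|u|)$ on an interval of length at most $1$. Then, for all $\delta>0$,
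\[
\int(|y|+|u|)\one_{|y|\le\delta}\,ds\le C\delta,
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
We measure $(y,u)$ in the norm $|y|+|u|$. Split the interval into a bounded number of pieces, on each of which $(y,u)$ stays within $M/10$ of its initial value, where $M$ is the norm of that value. If $M\le4\delta$, the bound on that piece is immediate.

Suppose that $M>4\delta$ and that $|y(s_0)|\le\delta$ for some $s_0$ in the piece. Then $|u(s_0)|\ge M/2$ and $|u-u(s_0)|\le M/5$. The component of $y$ along $u(s_0)$ therefore increases at rate at least $M/4$, so the time spent in $\{|y|\le\delta\}$ is at most $8\delta/M$.
\end{proof}

\end{document}
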